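# The distribution of the $p$-rank of class groups of elementary abelian $p$-extensions of $\mathbb Q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $n\ge2$, we determine the limiting distribution of $\operatorname{rk}_p\operatorname{Cl}(K)$ as $K$ runs over the $(\mathbb Z/p)^n$-extensions of $\mathbb Q$ ordered by discriminant. The rank is an explicit linear function of the number of ramified primes plus a nonnegative defect. The defect has a Cohen–Lenstra law if $p$ is odd, has Malle's law if $p=2$ and $n$ is even, and vanishes for 100% of fields if $p=2$ and $n$ is odd. The rank itself obeys an Erdős–Kac law.

## 1. Introduction

Fix a prime $p$ and $n\ge2$, and put $V=\mathbb F_p^n$. A *$V$-field* is a Galois extension $K/\mathbb Q$ with group isomorphic to $V$. For $p=2$ these are the multiquadratic fields. Let $\omega=\omega(K)$ be the number of ramified finite primes. The Cohen–Lenstra–Martinet heuristics make no prediction for $\operatorname{rk}_p\operatorname{Cl}(K)$. We determine its distribution.

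### Previous results

The cyclic case is understood through genus theory and Gerth's conjectures, proved by Smith [S]; see also [FK, KP3]. For $n\ge2$ the following was known.

* Genus theory gives $\operatorname{rk}_p\operatorname{Cl}(K)\ge\omega-n-1$, so the rank tends to infinity in probability (cf. [W]). Liu [L1] gave upper and lower bounds in terms of the ramification type.
* Koymans and Pagano [KP1] bounded the narrow 2-rank by $2^{n-1}\omega-2^n+1$ when $K$ is generated by square roots of coprime products of primes $\equiv1\pmod 4$. They showed that this bound is attained infinitely often [KP2].
* Liu [L2] made conjectures on the quotients of $\operatorname{Cl}(K)$ attached to single rational characters. For odd $p$, Koymans and Liu [KL] proved a formula for the genus-type ranks of these quotients, valid for 100% of fields. The kernel of the map from $\operatorname{Cl}(K)[p^\infty]$ to the sum of these quotients has infinite average rank [L2].
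* There are 100% formulas for 4-ranks of biquadratic fields with one fixed quadratic subfield [FKP, KMS].
* Koymans and Smith [KS] predict that Selmer groups are usually within a bounded factor of a local lower bound. They prove this for families with constant Galois module. Our module varies with $K$.

To my knowledge, the distribution of the $p$-rank of the whole class group was not known for any pair $(p,n)$ with $n\ge 2$.

### The result

Put $d=n(p-1)$, $e=\lfloor d/2\rfloor$ and $b=(p^n-1)/(p-1)$. Define
$$\sum_j h_jt^j=(1+\dots+t^{p-1})^n,\qquad \sum_j a_jt^j=(1+\dots+t^{p-2})(1+\dots+t^{p-1})^{n-1},\qquad c=a_e .$$
For $p=2$ we have $c=\binom{n-1}{\lfloor n/2\rfloor}$.

Let $\iota=1$ if $K$ is imaginary, and let $\eta=1$ if $2$ has ramification index $4$ in $K$. Otherwise these numbers are $0$, as they always are for odd $p$. Set
$$\gamma(K)=c\,\omega+1-\sum_{j\ge e}h_j+\mathbf 1_{p=2}\Big(-h_{e+1}+\iota\sum_{j\ge e}a_j+\eta\binom{n-2}{e-1}\Big),$$
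$$\kappa(K)=\operatorname{rk}_p\operatorname{Cl}(K)-\gamma(K),\qquad \Pi_l=\prod_{i=1}^l(1-p^{-i}).$$

**Theorem.** *Every $V$-field has $\kappa(K)\ge0$. Choose $K$ uniformly among the $V$-fields with given $(\iota,\eta)$ and $|\operatorname{disc}K|\le D$, and let $D\to\infty$.*

1. *If $p=2$ and $n$ is odd, then $\mathbb P(\kappa=0)\to1$.*
2. *If $p$ is odd, then with $u=h_{e-1}$,*
$$\mathbb P(\kappa=l)\to p^{-l(l+u)}\frac{\Pi_\infty}{\Pi_l\,\Pi_{l+u}}.$$
3. *If $p=2$ and $n$ is even, then with $u=(2-\iota)c+\frac\eta e\binom{n-2}{e-1}-\mathbf 1_{n\ge4}$,*
$$\mathbb P(\kappa=l)\to \frac{2^{-l(l+1)/2-ul}}{\Pi_l}\prod_{i>u}(1+2^{-i})^{-1}.$$
4. *In all cases,*
$$\frac{\operatorname{rk}_p\operatorname{Cl}(K)-cb\log\log D}{c\sqrt{b\log\log D}}$$
*tends in law to a standard Gaussian and is asymptotically independent of $\kappa$.*

The law in (2) is the Cohen–Lenstra rank law. The law in (3) is the one Malle [Ma] proposed for good primes in the presence of roots of unity. The first cases are as follows.

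| $(p,n)$ | $\gamma(K)$ | law of $\kappa$ |
|---|---|---|
| $(2,2)$ | $\omega-3+\iota+\eta$ | (3) with $u=2-\iota+\eta$ |
| $(2,3)$ | $2\omega-9+3\iota+\eta$ | $0$ |
| $(2,4)$ | $3\omega-14+4\iota+2\eta$ | (3) with $u=5-3\iota+\eta$ |
| $(2,5)$ | $6\omega-35+11\iota+3\eta$ | $0$ |
| $(3,2)$ | $2\omega-5$ | (2) with $u=2$ |

### Method

Our moment computation resembles the proof of Miller's Erdős–Kac theorem for ramified primes [M]. He reads a finite sum of Euler products as a mixture, with possibly signed weights, of *latent classes*, within each of which the primes are independent. One then identifies the dominant classes and shows that they have the same local behaviour.

A similar structure appears twice in the moments of class groups. In Lemma 6.1 the latent classes are subspaces, and Proposition 2.3 identifies the dominant ones. For $p=2$, quadratic reciprocity produces a second, signed mixture (6.1), indexed by alternating forms. Miller's theorem itself supplies the Gaussian in (4).

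To reach these moments we filter $\mathbb F_p[V]$ by powers of its augmentation ideal, in the spirit of [KP1] and of Lackenby's homology bounds [La]. We use the Greenberg–Wiles formula as in [KL, KS]. The higher Rédei-type symbols, which enter the class rank in general, turn out to be irrelevant for 100% of fields. The character sum estimates follow the pattern of [HB, FK, S].

Throughout, $C$ and $\delta$ are positive constants that may change from line to line. All constants may depend on $p$, $n$ and the order $r$ of a moment.

## 2. The graded group ring

Let $R=\mathbb F_p[V]$, with augmentation ideal $\mathfrak m$. Put $A=\bigoplus A_j$, where $A_j=\mathfrak m^j/\mathfrak m^{j+1}$ and $A_{-1}=0$. Identify $x\in V$ with the class of $[x]-1$ in $A_1$. For any basis $\mathbf e_1,\dots,\mathbf e_n$ of $V$,
$$R=\mathbb F_p[X_1,\dots,X_n]/(X_i^p),\quad X_i=[\mathbf e_i]-1,\qquad A=\mathbb F_p[\mathbf e_1,\dots,\mathbf e_n]/(\mathbf e_i^p).$$
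For $p=2$, $A$ is the exterior algebra of $V$.

Write $A_j[I]$ for the part of $A_j$ killed by $I\subseteq V$. Monomial bases show that $\dim A_j=h_j$ and that $A_j[V]=0$ for $j<d$. For $x\ne0$ they give $\dim xA_j=a_j$ and $A[x]=x^{p-1}A$.

Let $\int$ denote the coefficient of the top monomial. The pairing $\int ww'$ on $A_j\times A_{d-j}$ is perfect, and $A_{d-j}[x]^\perp=xA_{j-1}$. Fix a set $\mathcal P\subset V$ of representatives for the $b$ lines in $V$.

We have
$$a_{j-1}<a_j\quad(0\le j<d/2),\qquad a_{e-1}=a_e\quad(d\text{ even}).\tag{2.1}$$
Indeed $a_j-a_{j-1}=h'_j-h'_{j-p+1}$, where the $h'_i$ are the coefficients of $(1+\dots+t^{p-1})^{n-1}$. This settles $n=2$. For $n\ge3$, the $h_i'$ are symmetric and, within their support, decrease strictly away from the centre. The index $j$ is closer to the centre than $j-p+1$ if $j<d/2$, and equally close if $j=d/2$.

The following lemma is well known.

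**Lemma 2.1.** *For $0\le j\le d$, the representation $A_j$ of $GL(V)$ is irreducible.*

*Proof.* For $i\ne l$ put $D_{il}=\mathbf e_i\,\partial/\partial\mathbf e_l$. The transvection $\mathbf e_l\mapsto\mathbf e_l+t\mathbf e_i$ acts as $\sum_{m<p}t^mD_{il}^m/m!$. By interpolation in $t$, a stable subspace $U\neq0$ is preserved by every $D_{il}$.

Long products of the $D_{il}$ with $i<l$ vanish, so $U$ contains a nonzero vector killed by all of these. Each monomial in that vector is also killed. The vector is therefore a multiple of the unique monomial of degree $j$ of the shape $\mathbf e_1^{p-1}\cdots\mathbf e_l^{p-1}\mathbf e_{l+1}^g$.

If $U\ne A_j$, the same argument applies to $U^\perp\subseteq A_{d-j}$. After reversing the variables in one of them, the two monomials pair nontrivially, a contradiction. ∎

**Lemma 2.2.** *Let $d$ be even. An endomorphism $\theta$ of $A_e$ preserving $xA_{e-1}$ and $A_e[x]$ for all $x\in\mathcal P$ is a scalar.*

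*Proof.* We use twice the fact that eigenvectors forming a minimal dependent set have the same eigenvalue.

Write $e=l(p-1)+g$ with $1\le g\le p-1$. Then $l\le n-2$. For an $l$-dimensional subspace $W\subset V$, let $\pi_W$ be the product of the $(p-1)$-th powers of a basis. The space
$$A_e[W]=\pi_WA_g\cong\operatorname{Sym}^g(V/W)$$
is preserved by $\theta$. Inside it, $\theta$ preserves the multiples of each linear form. It therefore preserves the forms vanishing at any given point of $\mathbb P((V/W)^*)$, so evaluations at points are eigenvectors of the transpose.

On a projective line, any $g+2\le p+1$ evaluations form a minimal dependent set. The evaluations span the dual space because $g<p$. Hence $\theta$ acts on $A_e[W]$ as a scalar $\theta_W$.

If $l\ge1$, take $W_0\subset W_1$ of dimensions $l-1$ and $l+1$, and take $y\notin W_1$. The $p+1$ vectors $\pi_{W_0}x^{p-1}y^g$, for $x\in\mathbb P(W_1/W_0)$, form a minimal dependent set by Vandermonde's determinant. So $\theta_W$ is constant for $W_0\subset W\subset W_1$, and hence independent of $W$. The spaces $A_e[W]$ span $A_e$ by Lemma 2.1. ∎

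**Proposition 2.3.** *Let $0\le j\le d/2$. For a subspace $U\subseteq A_j^r=A_j\otimes\mathbb F_p^r$ put*
$$f(U)=\sum_{x\in\mathcal P}\big(\dim(U\cap xA_{j-1}^r)-\dim xU\big).$$
*Then $f(U)\le0$. Equality implies $U=A_j\otimes E$ for a subspace $E\subseteq\mathbb F_p^r$, with $E=0$ if $j<d/2$.*

*Proof.* Let $Y$ run through the list of the $2b$ subspaces $xA_{j-1}$ and $A_j[x]$. Then
$$f(U)=\sum_Y\dim(U\cap Y^r)-b\dim U .$$
Thus $f(U+U')+f(U\cap U')\ge f(U)+f(U')$, and the maximizers of $f$ are closed under sums and intersections.

Suppose $r=1$. The largest maximizer is $GL(V)$-stable, so it is $0$ or $A_j$. Since $f(A_j)=b(a_{j-1}-a_j)$, (2.1) shows that the maximum is $0$. It also shows that $0$ is the only maximizer if $j<d/2$.

If $j=d/2$, let $U$ be a minimal nonzero maximizer. Its translates span $A_j$, and each translate meets any other maximizer in $0$ or in itself. So $A_j=\bigoplus U_i$ for certain translates $U_i$. The equality $\sum f(U_i)=f(A_j)$ forces $Y=\bigoplus(Y\cap U_i)$ for every $Y$. By Lemma 2.2 the projections onto the $U_i$ are scalars, so $U=A_j$.

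For $r>1$, let $U'$ and $U''$ be the kernel and image of the last projection on $U$. By induction, $f(U)\le f(U')+f(U'')\le0$. Suppose equality holds. Then $U'=A_j\otimes E'$, and we may assume $U''=A_j$, so that $j=d/2$. Now $U/U'$ is the graph of a map $A_j\to A_j\otimes(\mathbb F_p^{r-1}/E')$. Equality also forces $U\cap Y^r$ to project onto $Y$ for every $Y$. The components of this map therefore preserve every $Y$, so they are scalars. ∎

**Lemma 2.4.** *Let $g:V\to A_j$ be linear, with $g(x)\in xA_{j-1}$ and $xg(y)=yg(x)$ for all $x,y$. Then $g(x)=xm$ for some $m\in A_{j-1}$.*

*Proof.* Suppose $g$ vanishes on $\mathbf e_1,\dots,\mathbf e_{i-1}$. Then these elements kill $g(\mathbf e_i)$. So $g(\mathbf e_i)=\mathbf e_im$ with $m$ divisible by $(\mathbf e_1\cdots\mathbf e_{i-1})^{p-1}$. Subtract $x\mapsto xm$ from $g$ and continue. ∎

## 3. Reduction to the middle layer

Let $\Gamma$ be the absolute Galois group of $\mathbb Q$, and let the surjection $\varphi:\Gamma\to V$ cut out $K$. Then $\Gamma$ acts on $R$ through $\varphi$. Let $\Gamma_v\supseteq\mathcal I_v$ be decomposition and inertia groups, with $\mathcal I_\infty=\Gamma_\infty$. Put $\varphi_v=\varphi|_{\Gamma_v}$ and $I_v=\varphi(\mathcal I_v)$.

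Let $Z_v$ be the space of cocycles $\Gamma_v\to R$ that restrict to coboundaries on $\mathcal I_v$. Let $Z$ be the space of global cocycles lying in every $Z_v$. Shapiro's lemma, Mackey's formula and class field theory give
$$Z/\partial R\cong\operatorname{Hom}(\operatorname{Cl}(K),\mathbb F_p).$$

For an ideal $N$, write $Z(N)$ and $Z_v(N)$ for the cocycles in these spaces with values in $N$. Reducing an element of $Z_v(\mathfrak m^j)$ modulo $\mathfrak m^{j+1}$ gives its *leading term*, a homomorphism $\Gamma_v\to A_j$. Let $\Lambda_{v,j}$ be the space of these leading terms.

**Lemma 3.1.** *We have $\Lambda_{\infty,j}=\varphi_\infty A_{j-1}$. For finite $v$, let $\nu_v:\Gamma_v\to\mathbb F_p$ be the unramified character sending Frobenius to $1$. Then*
$$\Lambda_{v,j}=\varphi_vA_{j-1}+\nu_vA_j[I_v],\qquad \dim\Lambda_{v,j}=h_{j-1}-\dim A_{j-1}[I_v]+\dim A_j[I_v].$$

*Proof.* Use a basis of $V$ extending a basis of $I_v$. If $x$ is the image of complex conjugation, then $Z_\infty\cong([x]-1)R$. This gives the first claim.

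Let $v$ be finite. Coboundaries give the leading terms $\varphi_vA_{j-1}$. Each element of $A_j[I_v]$ lifts to $R^{I_v}\cap\mathfrak m^j$, so unramified cocycles give $\nu_vA_j[I_v]$. Restriction to inertia shows that the sum of these two spaces has the stated dimension.

These dimensions add up to $p^n$ over $0\le j\le d$. Restriction to inertia also gives $\dim Z_v=(p^n-\dim R^{I_v})+\dim R^{I_v}=p^n$. So there are no other leading terms. ∎

Define
$$\operatorname{Sel}_j=\{\xi\in\operatorname{Hom}(\Gamma,A_j):\xi|_{\Gamma_v}\in\Lambda_{v,j}\text{ for all }v\}\ \supseteq\ B_j=\varphi A_{j-1}.$$
Here $\dim B_j=h_{j-1}$. Let $\operatorname{Sel}_j^*\subseteq H^1(\mathbb Q,A_{d-j}\otimes\mu_p)$ be the dual Selmer group, defined by the annihilators of the $\Lambda_{v,j}$.

Call $K$ **generic** if the following hold for all $0\le j<d/2$:

* $\operatorname{Sel}_j=B_j$;
* $\operatorname{Sel}^*_{d-j}=0$ if $p$ is odd, and $\operatorname{Sel}_{d-j}^*\subseteq B_j$ if $p=2$.

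**Proposition 3.2.** *We always have $\kappa(K)\ge0$. If $K$ is generic, then $\kappa(K)=0$ for odd $d$, and $\kappa(K)=\dim\operatorname{Sel}_e/B_e$ for even $d$.*

*Proof.* Put $N=\mathfrak m^{e+1}$ and $N^*=\operatorname{Hom}(N,\mu_p)$. Let $\mathcal L_v\subseteq H^1(\mathbb Q_v,N)$ be the image of $Z_v(N)$. This is the unramified subgroup at unramified primes. These conditions and their annihilators define $\operatorname{Sel}(N)$ and $\operatorname{Sel}(N^*)$.

*Step 1: the lower bound.* The Greenberg–Wiles formula [NSW, 8.7.9] states that
$$\dim\operatorname{Sel}(N)-\dim\operatorname{Sel}(N^*)=\dim N^\Gamma-\dim (N^*)^\Gamma+\sum_v(\dim\mathcal L_v-\dim N^{\Gamma_v}).$$
The term at $v$ equals $\dim Z_v(N)-\dim N$. By Lemma 3.1, for finite $v$ this is $h_e-\dim A_e[I_v]$. It equals $0$, $c$ or $c+\binom{n-2}{e-1}$ according as $\dim I_v$ is $0$, $1$ or $2$. The last case occurs only for $p=v=2$. Also $\dim Z_\infty(N)=\iota\sum_{j\ge e}a_j$.

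We have $\dim(N^*)^\Gamma=\mathbf 1_{p=2}\,h_{e+1}$ and $\dim Z(N)=\dim\operatorname{Sel}(N)+\dim N-\dim N^\Gamma$. Finally, $Z(N)\cap\partial R=\partial\mathfrak m^e$ has dimension $\sum_{j\ge e}h_j-1$. Therefore
$$\dim Z(N)/\partial\mathfrak m^e=\gamma(K)+\dim\operatorname{Sel}(N^*).\tag{3.1}$$
This proves $\kappa\ge0$. From now on let $K$ be generic.

*Step 2: $\operatorname{Sel}(N^*)=0$.* Filter $N^*$ by $N^*_j=\operatorname{Hom}(N/\mathfrak m^{j+1},\mu_p)$ for $e\le j\le d$. Represent a nonzero Selmer class by a cocycle $z'$ with values in $N_j^*$, where $j>e$ is minimal.

The cup product of $z'$ with $z\in Z_v(\mathfrak m^j)$ vanishes. It depends only on the leading term of $z$ and on the image $\bar z'$ of $z'$ in $N_j^*/N_{j-1}^*$. Hence the class of $\bar z'$ lies in $\operatorname{Sel}^*_j$.

For odd $p$, it follows that $\bar z'$ is a coboundary. Subtracting a lift contradicts minimality.

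For $p=2$, the coefficient of the identity in a product is an invariant pairing on $R$. It identifies $N^*$ with $R/\mathfrak m^{d-e}$, and $N_j^*$ with the image of $\mathfrak m^{d-j}$. Genericity gives $\bar z'=\varphi m$ with $m\in A_{d-j-1}$. Subtracting the coboundary of a lift of $m$ again contradicts minimality.

*Step 3: the remaining layers.* Since $\operatorname{Sel}_j=B_j$ for $j<d/2$, successive subtraction of coboundaries moves every element of $Z$ into $Z(\mathfrak m^{\lceil d/2\rceil})$. For odd $d$ this space is $Z(N)$, and (3.1) finishes the proof.

For even $d$ we obtain an exact sequence
$$0\to Z(N)/\partial\mathfrak m^e\to Z/\partial R\to\operatorname{Sel}_e/B_e.$$
It remains to show that the last map is onto. Let $\xi\in\operatorname{Sel}_e$. The obstruction to lifting $\xi$ to a cocycle in $\mathfrak m^e$ is an everywhere locally trivial class in $H^2(\mathbb Q,N)$. By Poitou–Tate duality [NSW, §8.6], the group of such classes is dual to the group of everywhere locally trivial classes in $H^1(\mathbb Q,N^*)$. The latter vanishes by Step 2, so a lift $z$ exists.

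Locally, $z$ differs from an element of $Z_v(\mathfrak m^e)$ by a cocycle in $N$. The Poitou–Tate sequence
$$H^1(\mathbb Q,N)\to\bigoplus_vH^1(\mathbb Q_v,N)/\mathcal L_v\to\operatorname{Sel}(N^*)^\vee=0$$
shows that $z$ can be corrected by a global cocycle in $N$ so as to lie in $Z$. ∎

## 4. Equations in residue symbols

Let $F=\mathbb Q(\zeta)$, with $\zeta$ a primitive $p$-th root of unity. A prime $\mathfrak q$ of $F$ of prime norm $q\equiv1\pmod p$ defines a character $\chi_{\mathfrak q}:(\mathbb Z/q)^\times\to\mathbb F_p$ by $\zeta^{\chi_{\mathfrak q}(a)}=(a/\mathfrak q)_p$. Every nonzero such character arises exactly once.

For odd $p$, fix a character $\chi_0$ of order $p$ and conductor $p^2$. For $p=2$, let $\chi_{-1}$ and $\chi_0$ be the characters of $\mathbb Q(\sqrt{-1})$ and $\mathbb Q(\sqrt2)$. Put $q_0=p$. Every homomorphism $\Gamma\to V$ is then uniquely of the form
$$\varphi=\sum_{i\le k}\chi_ix_i .$$
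Here $x_i\in V$ for $i\le0$. For $1\le i\le k$ we have $x_i\in\mathcal P$ and $\chi_i=\chi_{\mathfrak q_i}$, with norms $q_1<\dots<q_k$.

For $i\ge0$ define the *symbol* $\ell_{il}=\chi_l(q_i)$, with $\ell_{il}=0$ if $\chi_l$ ramifies at $q_i$. For $p=2$ write $\epsilon_i=\ell_{i,-1}$. Quadratic reciprocity says that
$$\ell_{li}=\ell_{il}+\epsilon_i\epsilon_l\qquad(i\ne l,\ \ i,l\ge0).\tag{4.1}$$

Let $\sigma_i$ be the local Artin symbol of $q_i$ at $q_i$, so that $\chi_l(\sigma_i)=\ell_{il}$ for all $l$. Let $\tau_i$ be an inertia element with $\chi_i(\tau_i)=1$. These two elements form a basis of $\Gamma_{q_i}^{\rm ab}/p$, except when $q_i=2$.

Fix $j$ and $r$, and put $M=A_j^r$. On $V\oplus M$ define
$$[(x,w),(y,w')]=xw'-yw\in A_{j+1}^r .$$
Call $(x,w)$ **admissible** if $w\in xA_{j-1}^r$. For $\xi=\sum_{i\le k}\chi_i\xi_i$ with $\xi_i\in M$, put
$$\Xi=(\varphi,\xi),\qquad t_i=(x_i,\xi_i),\qquad s_i=\Xi(\sigma_i)=\sum_l\ell_{il}t_l .$$
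For $p=2$, the value of $\Xi$ at complex conjugation is $s_\infty=t_{-1}+\sum_{i\ge1}\epsilon_it_i$. Consider the condition
$$t_i\text{ is admissible and }[t_i,s_i]=0.\tag{$C_i$}$$

**Lemma 4.1.**

1. *For odd $p$, $\operatorname{Sel}_j^r$ consists of the $\xi$ satisfying $(C_i)$ for $0\le i\le k$. For $p=2$, it consists of the $\xi$ satisfying $(C_i)$ for $1\le i\le k$ and the local conditions at $2$ and $\infty$. These two conditions depend only on $(t_{-1},t_0,s_0)$ and on $s_\infty$ respectively.*
2. *For $p=2$, every element of $\operatorname{Sel}^*_{d-j}$ is such a $\xi$, with $r=1$, satisfying $(C_i)$ for $1\le i\le k$.*
3. *For odd $p$, every element of $\operatorname{Sel}_{d-j}^*\subseteq\mathbb Q^\times\otimes A_j$ has the form $\sum_{i=0}^kq_i\otimes w_i$, where for $1\le i\le k$,*
$$w_i\in x_iA_{j-1},\qquad x_i\sum_l\ell_{li}w_l=\Big(\sum_l\ell_{il}x_l\Big)w_i.\tag{4.2}$$

*Proof.* At primes outside $\{q_0,\dots,q_k\}$ all the conditions are the unramified ones. This gives the stated shapes.

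By Lemma 3.1, the Selmer condition at an odd $q_i$ says that $\xi(\tau_i)=x_im$ for some $m$, and that $x_i$ kills $\xi(\sigma_i)-\varphi(\sigma_i)m$. This is $(C_i)$, which proves (1).

For the dual groups, orthogonality to $\nu_{q_i}A_{d-j}[x_i]$ says that $\xi_i$, or $w_i$, lies in $x_iA_{j-1}$. Orthogonality to $\varphi_{q_i}A_{d-j-1}$ says that the local cup product with $\varphi$ vanishes in $A_{j+1}$.

For $p=2$ and $i\ge1$, the tame Hilbert symbol is
$$\operatorname{inv}_{q_i}(\chi\cup\chi')=\chi(\tau_i)\chi'(\sigma_i)+\chi(\sigma_i)\chi'(\tau_i)+\epsilon_i\chi(\tau_i)\chi'(\tau_i).\tag{4.3}$$
Since $x_i\xi_i=0$, this gives (2).

For odd $p$, the cup product is computed by the local Artin map at $q_i$. Through this map, $\varphi$ sends $q_i$ to $\sum_l\ell_{il}x_l$, and sends $q_l$ to $-\ell_{li}x_i$ for $l\neq i$. This gives (3). ∎

## 5. The symbols may be treated as random

Fix the $x_i$ with $i\le0$. Let $\mathcal F(X)$ be the set of $\varphi$ with these coefficients and with $q_1\cdots q_k\le X$. The Selberg–Delange theorem gives $|\mathcal F(X)|\sim CX(\log X)^{b-1}$. Applied to proper subspaces of $V$, it also shows that almost all $\varphi$ are surjective.

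Put $L=\log\log X$. Miller's theorem [M, Theorem 4.1], for the height $q_1\cdots q_k$, gives
$$(k-bL)/\sqrt{bL}\ \longrightarrow\ \mathcal N(0,1)\quad\text{in law on }\mathcal F(X).\tag{5.1}$$
Fixing the coefficients with $i\le0$ does not affect the law of $k$.

Put $k_0=\lfloor\sqrt L\rfloor$, and call an index $i$ **large** if $i>k_0$. By the Landau–Page theorem, at most one primitive real Dirichlet character of conductor at most $\exp(L^4)$ has a real zero exceeding $1-\delta L^{-4}$. Call its conductor $Q_1$, if it exists. Necessarily $Q_1\to\infty$ with $X$.

Call $\varphi$ **good** if:

* (i) $L\le k\le2bL$;
* (ii) $q_{k_0+1}>\exp(L^{10})$;
* (iii) for each $x\in\mathcal P$, the number of large $i$ with $x_i=x$ is within $L^{2/3}$ of $k/b$;
* (iv) if $p=2$ and $Q_1$ exists, then $Q_1\nmid8q_1\cdots q_{k_0}$.

Almost all $\varphi$ are good. Condition (i) follows from (5.1). Condition (iii) follows from Chebyshev's inequality, since the $x_i$ are independent and uniform given the primes. For $m\le\sqrt X$, the proportion of $\varphi$ with $m\mid q_1\cdots q_k$ is $O(p^{n\omega(m)}/m)$. This gives (iv). It also shows that the mean number of $q_i\le\exp(L^{10})$ is $O(\log L)$, which gives (ii).

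Call a symbol $\ell_{il}$ with $i\ne l$ **free** if $\max(i,l)$ is large and, when $p=2$, also $i>l$.

**Lemma 5.1.** *Fix $k$ satisfying* (i). *Let $\lambda$ be a nonzero linear form in the free symbols, and let $\theta$ be a function of $\mathfrak q_1,\dots,\mathfrak q_{k_0}$ with $|\theta|\le1$. Summing over the tuples $(\mathfrak q_i)$ with $q_1\cdots q_k\le X$ that satisfy* (ii) *and* (iv), *we have*
$$\sum\theta\,\zeta^{\lambda}\ll X\exp(-\delta L^2).$$

*Proof.* We use two standard estimates for a nonprincipal ray class character $\psi$ of $F$ of order $p$ and modulus $Q\infty$, where $Q\in\mathbb N$.

* (a) $\sum_{\mathrm N\mathfrak a\le T}\psi(\mathfrak a)\ll Q^CT^{1-\delta}$ (Landau [Lan]).
* (b) Suppose $Q\le\exp(L^4)$ and $T\ge\exp(L^{10})$, and suppose $\psi$ is not induced by the exceptional character when $p=2$. Then the sum over primes satisfies $\sum_{\mathrm N\mathfrak r\le T}\psi(\mathfrak r)\ll T\exp(-\delta L^5)$ [IK, Theorems 5.13 and 5.35]. For odd $p$ there is no exceptional zero, since $\psi$ is not real.

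Let $l$ be the largest index occurring in $\lambda$. It is large. The part of $\zeta^\lambda$ that depends on $\mathfrak q_l$ is a nonempty product $\prod_{i\in J}\psi_i(\mathfrak q_l)$, where
$$\psi_i(\mathfrak r)=(q_i/\mathfrak r)_p^{\alpha_i}\,\zeta^{\beta_i\chi_i(\mathrm N\mathfrak r)},\qquad(\alpha_i,\beta_i)\ne(0,0),$$
and the first factor is absent for $p=2$.

For $i\ge1$, the character $\psi_i$ has modulus $p^3q_i\infty$ and is ramified at some prime above $q_i$. Indeed, each nontrivial factor is ramified there. For odd $p$ the two factors lie in different eigenspaces of $\operatorname{Gal}(F/\mathbb Q)$, so their ramification cannot cancel at all primes above $q_i$. In the same way, a nonempty product of the $\psi_i$ with $i\le0$ is nonprincipal.

Put $i=\max J$ and $z=\exp(L^2)$, and split the sum into two parts.

*The part with $i\le0$ or $q_i\le z$.* The character $\prod_J\psi_{i'}$ is nonprincipal, with $Q\le p^3z^k\le\exp(L^4)$. It is not exceptional, by (ii) and (iv). Fix all primes except $\mathfrak q_l$, and let $m$ be the product of their norms. Then $q_l$ runs over a subinterval of $(\exp(L^{10}),X/m]$. Primes of higher degree are negligible, so (b) bounds the sum by $O((X/m)\exp(-\delta L^5))$. The sum of $1/m$ over the fixed primes is $\exp(O(L))$, which suffices.

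*The part with $q_i>z$.* Write $\psi_{\mathfrak q}$ for $\psi_i$ when $\mathfrak q_i=\mathfrak q$. For $P\le P'$ and coefficients $|w(\mathfrak r)|\le1$ we claim that
$$S:=\sum_{\mathrm N\mathfrak q\le P}\Big|\sum_{\mathrm N\mathfrak r\le P'}w(\mathfrak r)\psi_{\mathfrak q}(\mathfrak r)\Big|\ll P^{1-\delta}P'.\tag{5.2}$$
Take a large fixed integer $g$ and put $T=(P')^g$. Hölder's inequality gives $S^g\ll P^{g-1}S'$, where
$$S'=\sum_{\mathfrak q}\Big|\sum_{\mathrm N\mathfrak a\le T}w_g(\mathfrak a)\psi_{\mathfrak q}(\mathfrak a)\Big|,\qquad |w_g|\le g!.$$
The character $\psi_{\mathfrak q}\bar\psi_{\mathfrak q'}$ is nonprincipal when $\mathrm N\mathfrak q\ne\mathrm N\mathfrak q'$. Cauchy's inequality in $\mathfrak a$ and (a) give
$$(S')^2\ll T(PT+P^CT^{1-\delta})\ll PT^2$$
for $g$ large enough. This proves (5.2).

Now fix all primes except $\mathfrak q_i$ and $\mathfrak q_l$. Let $m$ be the product of their norms, and put $Y=X/m$. Apart from $\psi_{\mathfrak q_i}(\mathfrak q_l)$, the two variables are coupled only by the conditions $q_i<q_l$ and $q_iq_l\le Y$.

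Cut both ranges into intervals of ratio $1+\Delta$, where $\Delta\ge1/z$. The boxes meeting the boundary of these two conditions contribute $O(\Delta Y\log X)$, by counting integer points. Each of the $O(\Delta^{-2}\log^2X)$ interior boxes contributes $O(Yz^{-\delta})$, by (5.2). Take $\Delta=z^{-\delta/3}$ and sum over the fixed primes. ∎

**The model.** Given a good $\varphi$, retain $k$, the $x_i$, and the symbols with no large index. Replace the free symbols by independent uniform elements of $\mathbb F_p$. For $p=2$, define the remaining symbols by (4.1). Write $\mathbb E$ for expectation in this model.

**Corollary 5.2.** *Suppose that, for each $k$ and $(x_i)$, the function $G$ is a sum of $\exp(O(L))$ indicators of systems of affine equations in the symbols. Suppose the coefficients of these equations do not depend on the primes. Then*
$$\sum_{\varphi\ \rm good}G=\sum_{\varphi\ \rm good}\mathbb E\,G+o(X).$$

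*Proof.* For $p=2$, first split according to the $2^k$ values of $(\epsilon_i)$, which makes (4.1) affine. Write each indicator as an average of additive characters. The characters involving no free symbol give exactly the expectation in the model. By Lemma 5.1 the others contribute $X\exp(O(L)-\delta L^2)$ in total, after summing over $k$ and $(x_i)$. ∎

The corollary applies to every count in the next section. There are $\exp(O(L))$ choices of $(\xi_i)$ or $(w_i)$, and for each choice $(C_i)$ and (4.2) are linear in the symbols. The conditions at $2$ and $\infty$ are handled by splitting according to the values of $s_0$ and $s_\infty$.

## 6. Latent classes and moments

We work in the model, where $\operatorname{Sel}_j$ is defined by the equations of Lemma 4.1. All estimates are uniform in the retained data.

Let $0\le j\le d/2$. The **latent class** of $\xi$ is the pair $T_1\subseteq T$, where $T$ is spanned by all the $t_i$ and $T_1$ by those with $i$ large. Both spaces project onto $V$, by (iii). Call $\xi$ **independent** if its $r$ components are linearly independent modulo $B_j$. Call it **full** if $j=d/2$ and $T_1=V\oplus M$. A full $\xi$ is independent.

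**Lemma 6.1.** *The expected number of independent $\xi$ that are not full and satisfy $(C_i)$ for all large $i$ is $O(\exp(-\delta L))$.*

*Proof.* Fix $\xi$. Choose $J\subseteq\{0,\dots,k\}$ indexing a basis of $T'=\operatorname{span}(t_l:l\ge0)$.

The $s_i$ with $i$ large and outside $J$ are independent and uniform in $T$. For odd $p$, this follows by varying only the $\ell_{il}$ with $l\in J$. For $p=2$, first condition on all the $\epsilon_i$. The same argument makes these $s_i$ independent and uniform in $\epsilon_it_{-1}+T'$. Then average over the $\epsilon_i$.

So the probability that $\xi$ satisfies the conditions is $\ll\prod_{i>k_0}|[t_i,T]|^{-1}$. By (iii), the contribution of the class $(T_1,T)$ is bounded by the finite Euler product
$$\exp(O(k_0))\prod_{i>k_0}\mathcal E(x_i)\le\exp(o(L))\Big(\prod_{x\in\mathcal P}\mathcal E(x)\Big)^{k/b},\qquad \mathcal E(x)=\sum_{\substack{t=(x,w)\in T_1\\ \text{admissible}}}\frac1{|[t,T]|}.$$
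There are $O(1)$ classes. It therefore suffices to show that an independent $\xi$ whose class has $\prod_x\mathcal E(x)\ge1$ is full.

Put $U=T\cap M$. The admissible elements of $T$ over $x$ form a coset of $U\cap xA_{j-1}^r$, or the empty set. Each satisfies $[t,T]\supseteq xU$. Hence
$$\mathcal E(x)\le\frac{|U\cap xA^r_{j-1}|}{|xU|},\qquad\prod_x\mathcal E(x)\le p^{f(U)}\le1 .$$
So equality holds throughout, and Proposition 2.3 gives $U=A_j\otimes E$. Moreover, $T$ has admissible elements over every $x\in\mathcal P$. All of them lie in $T_1$ and satisfy $[t,T]=xU$.

Thus $T/U$ is the graph of a linear map $V\to A_j\otimes(\mathbb F_p^r/E)$ whose components satisfy the hypotheses of Lemma 2.4. If $E\ne\mathbb F_p^r$, that lemma puts a nontrivial combination of the components of $\xi$ in $B_j$, contrary to independence. So $E=\mathbb F_p^r$, $j=d/2$ and $T=V\oplus M$. This space is spanned by its admissible elements, so $T_1=T$. ∎

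**Proposition 6.2.** *Almost all $\varphi\in\mathcal F(X)$ are generic.*

*Proof.* Apply Lemma 6.1 with $r=1$ and $j<d/2$, together with Lemma 4.1 and Corollary 5.2. This handles every condition except the dual groups for odd $p$.

For those, fix $(w_i)$ with span $U\ne0$, and let $J$ index a basis of $U$. Vary only the $\ell_{li}$ with $l\in J$ and with $i$ large and outside $J$. For these $i$, the right sides of (4.2) stay fixed, while the left sides are independent and uniform in $x_iU$. So (4.2) has probability $\ll\prod_{i>k_0}|x_iU|^{-1}$. The expected number of nonzero solutions is at most
$$\exp(o(L))\sum_{U\ne0}p^{f(U)k/b},$$
which tends to $0$ by Proposition 2.3. Apply Corollary 5.2 again. ∎

Now let $d$ be even and $j=e$. Let $\operatorname{Inj}_r$ be the number of linear injections $\mathbb F_p^r\to\operatorname{Sel}_e/B_e$. The number of independent $\xi\in\operatorname{Sel}_e^r$ is $p^{rh_{e-1}}\operatorname{Inj}_r$.

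**Proposition 6.3.** *Let $r\ge0$ and let $u$ be as in the Theorem. For odd $p$,*
$$\mathbb E\operatorname{Inj}_r=p^{-ur}+o(1).$$
*For $p=2$, fix $x_\infty\in V$ and put $\iota=\mathbf 1_{x_\infty\ne0}$. Let $\Omega$ be the event that $\varphi$ sends complex conjugation to $x_\infty$. Then*
$$\mathbb E[\mathbf 1_\Omega\operatorname{Inj}_r]=2^{-n}\,2^{\binom r2-ur}+o(1).$$

*Proof.* The case $r=0$ is immediate from (iii). Let $r\ge1$. By Lemma 6.1 we need only count full $\xi$, so $T=V\oplus M$.

For $x\ne0$, there are $|xA_{e-1}^r|=p^{cr}$ admissible elements over $x$. Each has $[t,T]=xM$, also of size $p^{cr}$, by (2.1). There are thus $p^{crk}$ admissible choices of $t_1,\dots,t_k$. Call such a choice **rich** if every admissible element over every $x\in\mathcal P$ occurs at a large index. Rich choices are full. By (iii), they form a proportion $1-o(1)$ of the admissible choices.

For odd $p$ and full $\xi$, the classes $s_i\bmod t_i$, for $0\le i\le k$, are independent and uniform in $T/\langle t_i\rangle$. If all the $t_i$ are admissible, then $\xi\in\operatorname{Sel}_e^r$ with probability $\prod_{i\ge0}|x_iM|^{-1}$. This is the reciprocal of the number of admissible choices of $t_0,\dots,t_k$. So the expected count is $1+o(1)$. Dividing by $p^{rh_{e-1}}$ gives the claim.

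For the rest of the proof let $p=2$.

*Step 1: a signed mixture.* Fix a full $\xi$ with $t_1,\dots,t_k$ admissible, and condition on all $\epsilon_i$ and $\ell_{i0}$. The vector $(s_i\bmod t_i)_{i\ge1}$ is an affine function of the remaining free symbols.

Consider a linear form $\sum_{i\ge1}\lambda_i(s_i)$, where $\lambda_i\in T^*$ and $\lambda_i(t_i)=0$. By (4.1), it is constant exactly when $\lambda_i(t_l)=\lambda_l(t_i)$ for all $i,l\ge1$ with $i$ or $l$ large. Choose a basis of $T$ among the $t_l$ with $l$ large. On this basis, $\beta(t_l,t_{l'})=\lambda_l(t_{l'})$ defines an alternating form, and the condition gives $\lambda_i=\beta(t_i,\cdot)$ for every $i\ge1$. Conversely, every alternating form $\beta$ on $T$ gives a constant
$$\rho(\beta)=\sum_{i\ge1}\beta(t_i,s_i).$$
By Fourier inversion, the conditional probability of $(C_1),\dots,(C_k)$ is
$$\sum_{\beta}(-1)^{\rho(\beta)}\prod_{i=1}^k\Big(\frac1{|T|}\sum_{\substack{s\in T\\ [t_i,s]=0}}(-1)^{\beta(t_i,s)}\Big).\tag{6.1}$$

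Each factor is $2^{-cr}$ or $0$. So the choices that are not rich contribute $o(1)$ in total. For $t=(x,xm)$ with $x\neq0$, the solutions of $[t,s]=0$ are the elements $s=(y,ym+xm')$. For a rich choice, the surviving $\beta$ are therefore those with
$$\beta\big((x,xm),(y,ym+xm')\big)=0\qquad(x,y\in V,\ \ m,m'\in A_{e-1}^r).\tag{6.2}$$
Let $\mathcal B$ be the space of these forms.

*Step 2: the surviving forms.* Taking $m=m'=0$ in (6.2) shows that $\beta$ vanishes on $V\times V$. Taking $m=0$ and $y=0$ gives $\beta((x,0),(0,xm'))=0$. By the universal property of exterior powers, $\beta((x,0),(0,w))=\lambda(xw)$ for a unique linear form $\lambda$ on $A_{e+1}^r$.

Every form $\lambda([\cdot,\cdot])$ lies in $\mathcal B$. Subtracting it leaves a form on $M$. Taking $y=0$ shows that each $xA_{e-1}^r$ is isotropic for this form. Write its blocks as $\int\theta(w)w'$ with $\theta\in\operatorname{End}(A_e)$. Since $(xA_{e-1})^\perp=A_e[x]=xA_{e-1}$, Lemma 2.2 shows that each $\theta$ is a scalar. Thus
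$$\beta\big((x,w),(y,w')\big)=\lambda(xw'+yw)+\sum_{\alpha,\alpha'=1}^r g_{\alpha\alpha'}\int w_\alpha w'_{\alpha'}.$$
This is alternating exactly when the matrix $g$ is symmetric.

What remains of (6.2) is $\sum_\alpha g_{\alpha\alpha}\int xy\,m_\alpha^2=0$. For $n\ge4$ this is automatic, since $m_\alpha^2=0$. For $n=2$ it says that $g$ has zero diagonal. Hence
$$\dim\mathcal B=rh_{e+1}+\binom r2+r\,\mathbf 1_{n\ge4}.\tag{6.3}$$

*Step 3: the signs.* We show that $\rho(\beta)=0$ for $\beta\in\mathcal B$ whenever $\xi$ satisfies the local conditions at $2$ and $\infty$.

For $n\ge4$, define a quadratic form on $A_e$ by $Q_0(\sum_I w_I\mathbf e_I)=\sum_{I\ni1}w_Iw_{I^c}$. Its polar form is $\int ww'$, so $Q_0(xm)$ is additive in $m\in A_{e-1}$. It vanishes when $m$ is a monomial, because the monomials of $xm$ then share a variable. So $Q_0(xm)=0$ for all $m$. Put
$$Q(x,w)=\lambda(xw)+\sum_{\alpha<\alpha'}g_{\alpha\alpha'}\int w_\alpha w_{\alpha'}+\sum_\alpha g_{\alpha\alpha}Q_0(w_\alpha),$$
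omitting the last sum for $n=2$. Then $Q$ has polar form $\beta$ and vanishes on all admissible elements.

By Dirichlet's theorem, every value of the free symbols is realized by actual primes, so we may use Hilbert reciprocity. Identify quadratic forms on $T$ with $\operatorname{Sym}^2T^*=H^2(T,\mathbb F_2)$, and consider $\Xi^*Q\in H^2(\mathbb Q,\mathbb F_2)$. By (4.3), its invariant at $q_i$, for $i\ge1$, is $\beta(t_i,s_i)+\epsilon_iQ(t_i)=\beta(t_i,s_i)$. Hence $\rho(\beta)$ is the sum of its invariants at $2$ and $\infty$.

The invariant at $\infty$ is $Q(s_\infty)$. This vanishes because the local condition makes $s_\infty$ admissible.

At $2$, Lemma 3.1 gives $\Xi=(\varphi_2,\varphi_2m)+(0,\nu_2w)$ with $w\in A_e[I_2]^r$. The pullback of $Q$ by the first summand is zero, because $Q$ vanishes on its image. What remains is
$$Q(0,w)\,\nu_2\cup\nu_2+\beta\big((\varphi_2,\varphi_2m),(0,w)\big)\cup\nu_2 .$$
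By (6.2), the character $\beta((\varphi_2,\varphi_2m),(0,w))$ vanishes on inertia. Both terms are thus cup products of unramified characters, and are zero.

*Step 4: the count.* For a rich choice, (6.1) now equals $|\mathcal B|2^{-crk}$ whenever the conditions at $2$ and $\infty$ hold. As the $\ell_{i0}$ and $\epsilon_i$ vary, $(s_0,s_\infty)$ is uniform in $T^2$.

The probability of $\Omega$ together with the condition at $\infty$ is therefore $2^{-n}2^{\iota cr}/|M|$. The triple $(\xi_{-1},\xi_0,\xi(\sigma_0))$ parametrizes $\operatorname{Hom}(\Gamma_2,M)$. So the probability of the condition at $2$, summed over $\xi_{-1}$ and $\xi_0$, is $|\Lambda_{2,e}|^r/|M|$.

We have $h_e=2c$. If $\dim I_2=2$, then $\dim A_j[I_2]=\binom{n-2}{j-2}$. In all cases Lemma 3.1 gives
$$\dim\Lambda_{2,e}=2c-\eta\left(\binom{n-2}{e-1}-\binom{n-2}{e-2}\right)=2c-\frac\eta e\binom{n-2}{e-1}.$$
The expected number of independent $\xi\in\operatorname{Sel}_e^r$, counted on $\Omega$, is therefore
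$$2^{-n}\,|\mathcal B|\,2^{r(\dim\Lambda_{2,e}+\iota c-4c)}+o(1).$$
Divide by $2^{rh_{e-1}}$, and use $h_{e-1}=h_{e+1}$ and (6.3). ∎

## 7. Proof of the Theorem

The inequality $\kappa\ge0$ is part of Proposition 3.2.

Each $V$-field corresponds to $|GL(V)|$ surjections $\varphi$. By the conductor–discriminant formula,
$$|\operatorname{disc}K|=\Delta_0\,(q_1\cdots q_k)^{p^n-p^{n-1}},$$
where $\Delta_0$ depends only on the $x_i$ with $i\le0$. These coefficients also determine $\eta$. Thus the surjections of discriminant at most $D$ fall into finitely many families $\mathcal F(X)$, each with $\log\log X=\log\log D+O(1)$.

For $p=2$, split each family according to $x_\infty$. By Corollary 5.2 and the case $r=0$ of Proposition 6.3, $x_\infty$ is asymptotically uniform and independent of $k$. It suffices to prove the Theorem in each of the resulting families.

The integer $d$ is odd exactly when $p=2$ and $n$ is odd. In that case Propositions 3.2 and 6.2 prove (1).

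Let $d$ be even. The same propositions show that $\kappa=\dim\operatorname{Sel}_e/B_e$ for almost all fields. By Corollary 5.2 and Proposition 6.3, the mean of $\operatorname{Inj}_r$ over good $\varphi$ tends to
$$\mu_r=p^{-ur}\quad(p\text{ odd}),\qquad \mu_r=2^{\binom r2-ur}\quad(p=2).$$
The laws of $\dim\operatorname{Sel}_e/B_e$ are therefore tight. Every subsequential limit has the moments $\mu_r$, since the next moment gives uniform integrability.

These moments determine the limit. Möbius inversion in the lattice of subspaces gives
$$\mathbb P(\kappa=l)=\sum_{r\ge l}(-1)^{r-l}p^{\binom{r-l}2}\binom rl_p\frac{\mu_r}{|GL_r(\mathbb F_p)|},$$
where $\binom rl_p$ is the Gaussian binomial coefficient. The interchange of sum and expectation is valid, because $\mu_r\le p^{\binom r2}$ makes the $r$-th term $O_l(p^{-r})$.

It remains to check that the laws in (2) and (3) have these moments. The number of injections $\mathbb F_p^r\to\mathbb F_p^l$ is $p^{lr}\Pi_l/\Pi_{l-r}$. Substitute $l=r+m$ and use the classical identities
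$$\sum_{m\ge0}\frac{p^{-m(m+v)}}{\Pi_m\Pi_{m+v}}=\frac1{\Pi_\infty}\quad(v=u+r),\qquad\sum_{m\ge0}\frac{2^{-m(m+1)/2-um}}{\Pi_m}=\prod_{i>u}(1+2^{-i}).$$
The moments are $\mu_r$ in both cases. This proves (2) and (3).

Finally, Corollary 5.2 and Proposition 6.3 are uniform in $k$. The same limit laws therefore hold after conditioning on $(k-bL)/\sqrt{bL}$ lying in any fixed interval of positive length. Since $\operatorname{rk}_p\operatorname{Cl}(K)=ck+\kappa+O(1)$ and $\kappa$ is tight, (4) follows from (5.1). ∎

## References

[FK] É. Fouvry, J. Klüners, *On the 4-rank of class groups of quadratic number fields*, Invent. Math. 167 (2007).

[FKP] É. Fouvry, P. Koymans, C. Pagano, *On the 4-rank of class groups of Dirichlet biquadratic fields*, arXiv:2003.11406.

[HB] D. R. Heath-Brown, *The size of Selmer groups for the congruent number problem, II*, Invent. Math. 118 (1994).

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

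[KL] P. Koymans, Y. Liu, *Statistics of bad parts of class groups*, arXiv:2512.22849.

[KMS] P. Koymans, A. Morgan, H. Smit, *The 4-rank of class groups of $K(\sqrt n)$*, arXiv:2101.03407.

[KP1] P. Koymans, C. Pagano, *Higher genus theory*, arXiv:1909.13871.

[KP2] P. Koymans, C. Pagano, *A sharp upper bound for the 2-torsion of class groups of multiquadratic fields*, arXiv:2009.08399.

[KP3] P. Koymans, C. Pagano, *On the distribution of $\mathrm{Cl}(K)[l^\infty]$ for degree $l$ cyclic fields*, J. Eur. Math. Soc. 24 (2022).

[KS] P. Koymans, A. Smith, *Tamagawa ratios and unbounded Selmer moments*, arXiv:2606.31649.

[La] M. Lackenby, *New lower bounds on subgroup growth and homology growth*, arXiv:math/0512261.

[Lan] E. Landau, *Verallgemeinerung eines Pólyaschen Satzes auf algebraische Zahlkörper*, Nachr. Ges. Wiss. Göttingen (1918).

[L1] Y. Liu, *On the $p$-rank of class groups of $p$-extensions*, arXiv:2212.09888.

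[L2] Y. Liu, *On the distribution of class groups of abelian extensions*, arXiv:2411.19318.

[Ma] G. Malle, *On the distribution of class groups of number fields*, Experiment. Math. 19 (2010).

[M] J. B. Miller, *Erdős–Kac theorems for discriminants of number fields*, arXiv:2606.07480.

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[S] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II*, arXiv:2207.05674, arXiv:2207.05143.

[W] W. Wang, *Distribution of the bad part of class groups*, arXiv:2211.10111.
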